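\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}[1]{\,{\rm e}^{#1}}
\newcommand{\Prob}{{\rm Prob}}
\newcommand{\PD}{{\rm PD}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\caC}{{\mathcal C}}
\newcommand{\caS}{{\mathcal S}}
\newcommand{\bsx}{{\boldsymbol x}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Poisson-Dirichlet law for quenched and annealed permutations]{The Poisson-Dirichlet law for quenched and annealed spatial random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{quote}
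{\small
{\bf Abstract.}
We consider random permutations of the lattice torus in dimension $d\geq3$, with exponentially decaying jump weights given by the resolvent of the Laplacian. We prove that the long cycles are macroscopic and that their lengths follow a Poisson-Dirichlet law. This establishes the quenched conjecture of Betz and Ueltschi for these weights. We also extend their annealed theorem to general jump densities, with a necessary and sufficient condition on bounded cycle weights.}

\vspace{1mm}
\noindent
{\footnotesize {\it 2020 Math.\ Subj.\ Class.:} 60K35, 82B20, 82B26.}
\end{quote}

\section{Introduction}

A spatial random permutation moves each of $N$ points in a large box by a short distance. When the points are dense enough, a positive fraction of them are expected to lie on cycles of length of order $N$. Betz and Ueltschi \cite{BU}, following work of S\"ut\H o \cite{Suto} on the ideal Bose gas, proved this for the \emph{annealed} model, where the positions are integrated out. They showed that the lengths of the long cycles follow a Poisson-Dirichlet law, and they conjectured the same law for \emph{quenched} models, where the positions are fixed. Our main result is a proof of this conjecture on the cubic lattice, for one family of jump weights. We also remove most of the hypotheses of the annealed theorem.

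The annealed model is tractable because its weight is a product over cycles. The theorem of \cite{BU} requires a jump density with positive Fourier transform, and cycle weights that converge at a certain rate. Elboim and Peled \cite{EP}, building on Bogachev and Zeindler \cite{BZ}, treated centered Schwartz densities with constant weights, including the critical regimes. K\"onig, Vogel and Zass \cite{KVZ} and Sun \cite{Sun} treated the ideal gas with other boundary conditions, and \cite{Sun} gives a general framework for Poisson-Kingman limits.

On the lattice the cycles exclude one another and this structure is lost. The Poisson-Dirichlet law has been supported by simulations \cite{GRU,GLU}, and by a split-merge heuristic \cite{GUW,GLU} modelled on Schramm's theorem for the complete graph \cite{Sch}. Hammond and Helmuth \cite{HH} made that heuristic rigorous for a directed model on asymmetric two-dimensional tori. On cubic tori, reflection positivity gives long-range order and, for bipartite weights, the existence of macroscopic cycles; see Taggi \cite{Tag}, Quitmann and Taggi \cite{QT}, and Klippel, Taggi and Wu \cite{KTW}. These results do not identify the law of the lengths. The closest work to ours is that of Benassi and Ueltschi \cite{BeU}. For a loop model related to the XY model, they proved that distant points form an even partition with the probability predicted by Poisson-Dirichlet. These probabilities do not determine the law either.

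As in \cite{BeU,NCSOS}, we color the cycles at random and relate the colors to a spin system with continuous symmetry. The new step concerns places where $k$ strands of long cycles come close to each other. Rewiring shows that the cycles connect these strands according to the Ewens distribution. The spin system shows that, given the colored permutation, two of these strands have the same color statistics as two independent points of the long cycles. For large $k$, these two facts force the cycle lengths to be close to those of an Ewens permutation.

\section{Setting \& results}

We write $\#\pi$ for the number of cycles of a permutation $\pi$, and $\ell^{(1)}\geq\ell^{(2)}\geq\dots$ for their lengths, followed by zeros. The Ewens distribution on the symmetric group $\caS_k$ gives $\sigma$ a probability proportional to $\theta^{\#\sigma}$. As $k\to\infty$, its cycle lengths divided by $k$ converge to the Poisson-Dirichlet distribution $\PD(\theta)$. Equivalently, $\PD(\theta)$ is the law of the decreasing rearrangement of $(U_1,(1-U_1)U_2,\dots)$, with $U_i$ independent beta$(1,\theta)$ variables; the latter sequence is its size-biased ordering \cite{ABT}. Convergence of random sequences, denoted $\Rightarrow$, means convergence of finite-dimensional distributions.

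We begin with the quenched model. Let $d\geq3$, $\Lambda=(\bbZ/L\bbZ)^d$ with $L$ even, and $N=L^d$. Let $\Delta$ be the lattice Laplacian. For $\beta>0$, put
\[
A=(1-\beta\Delta)^{-1}.
\]
Thus $A(x,\cdot)$ is the law of a simple random walk started at $x$ and stopped after a geometric number of steps, of mean $2d\beta$. It is the periodization of a strictly positive, exponentially decaying probability distribution on $\bbZ^d$. Increasing $\beta$ plays the role of increasing the density. A permutation of $\Lambda$ has probability
\be\label{model}
\Prob(\pi)=\frac1Z\,\theta^{\#\pi}\prod_{x\in\Lambda}A(x,\pi(x)).
\ee
Fix any sequence $\lambda_L\to\infty$ with $\lambda_L/N\to0$, and let $\nu_L$ be the fraction of sites on cycles longer than $\lambda_L$. Let
\[
\eps(k)=2\sum_{i=1}^d(1-\cos k_i),\qquad G=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{\dd k}{\eps(k)}.
\]

\begin{theorem}\label{thm lattice}
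Let $d\geq3$, $\beta>0$, and $\theta\in\{1,\frac32,2,\frac52,\dots\}$.
\begin{itemize}
\item[(a)] Every subsequential limit in law of $(\nu_L,\ell^{(1)}/N,\ell^{(2)}/N,\dots)$ has the form $(\nu,\nu P_1,\nu P_2,\dots)$, where $(P_i)$ has law $\PD(\theta)$ and is independent of $\nu$.
\item[(b)] In every such limit, $\nu\geq1-\theta G/\beta$ almost surely.
\end{itemize}
In particular, if $\beta>\theta G$, then as $L\to\infty$,
\[
\Bigl(\frac{\ell^{(1)}}{\nu_LN},\frac{\ell^{(2)}}{\nu_LN},\dots\Bigr)\Rightarrow\PD(\theta).
\]
\end{theorem}

Part (a) holds for every $\beta$. It implies that cycles of intermediate length carry no mass. The number $\theta G/\beta$ in (b) is the value of the annealed critical density \eqref{crit dens} for our jump distribution. When all cycles have weight one, we can say more.

\begin{theorem}\label{thm one}
Let $d\geq3$ and $\theta=1$. There are $\beta_{\rm c}\in[\frac1{2d},G]$ and a nondecreasing function $\nu(\beta)$, positive for $\beta>\beta_{\rm c}$, such that
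\begin{itemize}
\item[(a)] $\nu_L\to0$ in probability for all $\beta<\beta_{\rm c}$;
\item[(b)] for all but countably many $\beta>\beta_{\rm c}$, we have $\nu_L\to\nu(\beta)$ in probability and $(\ell^{(i)}/\nu(\beta)N)_{i\geq1}\Rightarrow\PD(1)$.
\end{itemize}
\end{theorem}

The proofs use the form of $A$ and the fact that $2\theta$ is an integer. They do not cover Gaussian jumps, other values of $\theta$, or Poisson distributed positions. For $\theta>1$ we do not prove that $\nu$ is deterministic.

We turn to the annealed model. Now $d\geq1$, $\Lambda=\bbR^d/L\bbZ^d$, and $N=\lfloor\rho L^d\rfloor$, where $\rho>0$ is fixed and $L\to\infty$ through real values. Let $p$ be a probability density on $\bbR^d$, with periodization $p_L(x)=\sum_{z\in\bbZ^d}p(x+Lz)$ and Fourier transform $\hat p(k)=\int\e{-2\pi{\rm i}k\cdot x}p(x)\dd x$. Given real numbers $\alpha_j$, the pair $(\bsx,\pi)\in\Lambda^N\times\caS_N$ has density
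\be\label{annealed}
\frac1{N!\,Z_N}\prod_{i=1}^Np_L(x_{\pi(i)}-x_i)\prod_{j\geq1}\e{-\alpha_jr_j(\pi)},
\ee
where $r_j$ is the number of cycles of length $j$. We assume that
\begin{gather}
\limsup_{L\to\infty}\,\sup_xp_L(x)<\infty,\qquad p_L(0)\to p(0),\label{A1}\\
\lim_{\delta\to0}\limsup_{L\to\infty}\frac1{|\Lambda|}\sum_{k\in\bbZ^d/L,\ 0<|k|<\delta}\frac1{1-|\hat p(k)|}=0.\label{A2}
\end{gather}
Condition \eqref{A1} holds, for instance, if $p(x)\leq C(1+|x|)^{-d-\epsilon}$. Condition \eqref{A2} is \emph{automatic} when $d\geq3$, since every density satisfies $1-|\hat p(k)|\geq c|k|^2$ near $0$. Both follow from the hypotheses of \cite{BU} and its addendum. Let
\be\label{crit dens}
\rho_{\rm c}=\sum_{j\geq1}\e{-\alpha_j}p^{*j}(0)\in[0,\infty],\qquad \nu=\max(0,1-\rho_{\rm c}/\rho).
\ee

\begin{theorem}\label{thm annealed}
Assume \eqref{A1}, \eqref{A2}, and $\alpha_j/j\to0$.
\begin{itemize}
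\item[(a)] $\lim_{K\to\infty}\lim_{L\to\infty}E\bigl(\frac1N\sum_{j>K}jr_j\bigr)=\nu$.
\item[(b)] Let $\nu>0$ and $\theta>0$, and let $(\alpha_j)$ be bounded. Then $(\ell^{(i)}/\nu N)_{i\geq1}\Rightarrow\PD(\theta)$ if and only if $\frac1m\sum_{j=1}^m\e{-\alpha_j}\to\theta$.
\item[(c)] Let $\nu>0$, and let $\alpha_i+\alpha_j-\alpha_{i+j}\to\infty$ as $\min(i,j)\to\infty$. Then $\ell^{(1)}/\nu N\Rightarrow1$.
\end{itemize}
\end{theorem}

This contains Theorems 2.1 and 2.2 of \cite{BU}. The jumps need not be symmetric, centered or smooth, and the weights need not converge. Part (c) covers $\alpha_j=\gamma\log j$, and also $\alpha_j=j^\gamma$ with $0<\gamma<1$.

Section \ref{sec spins} relates the lattice model to a spin system. Section \ref{sec direction} shows that long cycles only involve the direction of the magnetization. Theorems \ref{thm lattice} and \ref{thm one} are proved in Section \ref{sec lattice}. Section \ref{sec annealed}, which is independent of the others, contains the proof of Theorem \ref{thm annealed}.

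\section{Random permutations and spins}\label{sec spins}

Sections \ref{sec spins}--\ref{sec lattice} concern the model \eqref{model}, and $n=2\theta\geq2$. Constants never depend on $L$. We write $e_1,\dots,e_n$ for the standard basis of $\bbR^n$, and $B_R$ for a cube of side $R$.

\subsection{Colors and Gaussian moments}

Give the cycles independent uniform colors in $\{1,\dots,n\}$, and let $c_x$ be the color of the site $x$. The pair $(\pi,c)$ has probability $Z^{-1}2^{-\#\pi}\prod_xA(x,\pi(x))$.

Under $\bbE$, let $\phi=(\phi^1,\dots,\phi^n)$ consist of independent centered Gaussian fields on $\Lambda$ with covariance $A/2$. Define
\[
\la F\ra=\frac{\bbE\bigl[F\prod_x|\phi_x|^2\bigr]}{\bbE\bigl[\prod_x|\phi_x|^2\bigr]}.
\]
This is a rotation invariant ferromagnet. Its weight is $|\phi_x|^2\e{-|\phi_x|^2}$ at each site and $\e{-\beta|\phi_x-\phi_y|^2}$ at each edge.

A \emph{path} is a sequence $\gamma=(x_0,\dots,x_s)$ of distinct sites, with $s\geq0$; consecutive sites need not be neighbors. Let $A(\gamma)=\prod_tA(x_{t-1},x_t)$. We say that $\pi$ follows $\gamma$ if $\pi(x_{t-1})=x_t$ for $1\leq t\leq s$. With $\bar\gamma$ the reversed path and $u\in\bbR^n$, put
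\[
I^i_\gamma=\tfrac12\bigl(1_{\pi\text{ follows }\gamma}+1_{\pi\text{ follows }\bar\gamma}\bigr)1_{c_{x_0}=i},\qquad
g_\gamma(u)=A(\gamma)\frac{(u\cdot\phi_{x_0})(u\cdot\phi_{x_s})}{\prod_{x\in\gamma}|\phi_x|^2}.
\]
A \emph{loop} $\gamma$ is a cyclic sequence of distinct sites, and $A(\gamma)$ then includes the closing jump. For a loop, $I_\gamma^i$ is the indicator that $\gamma$ is a cycle of $\pi$ of color $i$, and $g_\gamma(u)=\frac12A(\gamma)\prod_{x\in\gamma}|\phi_x|^{-2}$.

A \emph{pattern} $\Gamma$ is a finite sequence of disjoint paths and loops $\gamma_t$, with colors $i_t$. We set $I_\Gamma=\prod_tI^{i_t}_{\gamma_t}$, $g_\Gamma=\prod_tg_{\gamma_t}(e_{i_t})$, and $A(\Gamma)=\prod_tA(\gamma_t)$.

\begin{proposition}\label{prop Wick}
For every pattern, $E(I_\Gamma)=\la g_\Gamma\ra$.
\end{proposition}

\begin{proof}
Consider $m$ disjoint paths with ends $a_t,b_t$. A pairing of the $2m$ labelled ends joins the paths into closed curves. Orienting these curves amounts to choosing an orientation of each path and a permutation $\sigma\in\caS_m$. Each pairing arises from $2^{\#\sigma}$ such choices. Wick's formula therefore reads
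\be\label{Wick}
\bbE\prod_{t=1}^m\phi^i_{a_t}\phi^i_{b_t}=2^{-m}\sum_{\text{orientations}}\ \sum_{\sigma\in\caS_m}2^{-\#\sigma}\prod_{t=1}^mA(\text{end}_t,\text{start}_{\sigma(t)}).
\ee
In $\bbE[g_\Gamma\prod_x|\phi_x|^2]$, expand $|\phi_x|^2=\sum_i(\phi_x^i)^2$ at the sites outside $\Gamma$. Regard these sites as paths with no steps, and apply \eqref{Wick} to each color. The result is $Z\,E(I_\Gamma)$. The empty pattern gives $Z=\bbE\prod_x|\phi_x|^2$.
\end{proof}

\subsection{Bounds on the spins}

We use Gaussian domination \cite{FSS}, which holds for nearest-neighbor interactions on even tori whatever the site weight. It states that, for $f:\Lambda\to\bbR$ with $\sum_xf_x=0$,
\be\label{GD}
\bigl\la\e{(f,\phi^1)}\bigr\ra\leq\exp\Bigl(\frac1{4\beta}\bigl(f,(-\Delta)^{-1}f\bigr)\Bigr).
\ee
Let $M_B=|B|^{-1}\sum_{x\in B}\phi_x$ and $M=M_\Lambda$. Let $Q(u)=N^{-1}\sum_x(u\cdot\phi_x)^2/|\phi_x|^2$.

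\begin{lemma}\label{lem bounds}\hfill
\begin{itemize}
\item[(a)] Each positive moment of $|\phi_0|$ is bounded uniformly in $L$, and so is the density of $\phi_0^1$. For $F\subset\Lambda$, $\la\prod_{x\in F}|\phi_x|^{-3}\ra\leq C^{|F|}$. For a pattern with at most $s$ sites,
\be\label{Lp}
E(I_\Gamma)\leq\la|g_\Gamma|^{5/4}\ra^{4/5}\leq C_sA(\Gamma).
\ee
\item[(b)] $\lim_{R\to\infty}\limsup_{L\to\infty}\la|M_{B_R}-M|^2\ra=0$.
\item[(c)] $\bigl(Q(e_1)-(M^1)^2-G/2\beta\bigr)_+\to0$ in probability.
\end{itemize}
\end{lemma}

\begin{proof}
Given $\phi$, put each site $x$ in a set $S$ independently, with probability $(\phi^1_x)^2/|\phi_x|^2$. Given $S$, the field $\phi^1$ has density proportional to $\e{-(\phi^1,A^{-1}\phi^1)}\prod_{x\in S}(\phi^1_x)^2$. By homogeneity,
\be\label{gamma}
(\phi^1,A^{-1}\phi^1)=N(M^1)^2+q,\qquad q:=\bigl(\phi^1-M^1,A^{-1}(\phi^1-M^1)\bigr),
\ee
is then a gamma variable with shape $N/2+|S|$. So $M^1$ has bounded moments. The same holds for $\phi_0^1-M^1$ by \eqref{GD}, since $N^{-1}\sum_{k\neq0}\eps(k)^{-1}\to G$, where $k$ runs over the dual torus.

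Given the other spins, $\phi_x$ has density $|y|^2/(|b|^2+n\sigma^2)$ with respect to a normal law with some mean $b$ and covariance $\sigma^2{\rm Id}$, where $\sigma^{-2}=2+4d\beta$. Hence the conditional density of $\phi^1_x$ is bounded uniformly in $b$. So is the conditional mean of $|\phi_x|^{-3}$, because $|y|^{-1}$ is locally integrable when $n\geq2$. We iterate this over $x\in F$. H\"older's inequality gives \eqref{Lp}.

By \eqref{GD} at second order, the $\limsup$ in (b) is at most
\[
C\int_{[-\pi,\pi]^d}\Bigl|\frac1{|B_R|}\sum_{x\in B_R}\e{{\rm i}k\cdot x}\Bigr|^2\frac{\dd k}{\eps(k)}.
\]
This tends to $0$ by dominated convergence.

For (c), average \eqref{GD} over a centered Gaussian $f$ with covariance $2tA^{-1}$ on the functions of zero sum. We get
\[
\la\e{tq}\ra\leq\prod_{k\neq0}\Bigl(1-t-\frac t{\beta\eps(k)}\Bigr)^{-1/2}.
\]
Take $t=L^{-5/2}$, so that $tL^2\to0$ and $tN\to\infty$. Markov's inequality gives $q/N\leq\frac12+\frac G{2\beta}+o(1)$ in probability. By \eqref{gamma}, $|S|/N\leq(M^1)^2+\frac G{2\beta}+o(1)$. Finally, $|S|/N-Q(e_1)\to0$ by Chebyshev's inequality.
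\end{proof}

\subsection{Spatial averages}

Let $B=B(L)\subset\Lambda$ with $|B|\to\infty$. We consider pairs
\be\label{XY}
X=\frac1{|B|}\sum_{x\in B}\sum_\Gamma f_L(\Gamma)I_{\Gamma+x},\qquad Y=\frac1{|B|}\sum_{x\in B}\sum_\Gamma f_L(\Gamma)g_{\Gamma+x}.
\ee
Here $\Gamma$ runs over the patterns that contain the origin and have at most $s$ sites, with $s$ fixed. The coefficients satisfy $0\leq f_L\leq1$ and
\be\label{tail}
\lim_{R\to\infty}\sup_L\sum_{{\rm diam}\,\Gamma>R}f_L(\Gamma)A(\Gamma)=0.
\ee
Notice that \eqref{tail} holds whenever $f_L(\Gamma)A(\Gamma)$ is bounded by the product of $A$ over a tree that spans the sites of $\Gamma$. We call $Y$ the \emph{spin version} of $X$. It is bounded in $L^{5/4}$, by \eqref{Lp}.

\begin{proposition}\label{prop transfer}
For finitely many such pairs, the L\'evy-Prokhorov distance between the laws of $(X_1,\dots,X_m)$ and $(Y_1,\dots,Y_m)$ tends to $0$.
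\end{proposition}

\begin{proof}
By \eqref{Lp} and \eqref{tail}, patterns of large diameter contribute little in $L^1$. So it suffices to treat the case where each $X_j$ involves one fixed pattern, with coefficient $1$. We may assume that $(X_j)\in[0,1]^m$ converges in law.

Define $Y_j'$ by deleting from $Y_j$ the terms with $|g_{\Gamma+x}|>\log|B|$. Then $Y_j-Y_j'\to0$ in $L^1$. Expand a product of $r$ variables $Y'_j$ as an average over $r$ translations. The terms where two patterns overlap contribute $O(|B|^{-1}\log^r|B|)$. In each other term the patterns form a single pattern, and \eqref{Lp} allows us to remove the truncation with a uniform error $o(1)$. Overlapping terms are also negligible for the $X_j$. By Proposition \ref{prop Wick}, the mixed moments of $(Y'_j)$ and $(X_j)$ have the same limits. A law on $[0,1]^m$ is determined by its moments, and the claim follows.
\end{proof}

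\section{Long cycles and magnetization}\label{sec direction}

Given $K\geq1$, we call a cycle \emph{long} if its length is at least $2K+2$. We shall let $K$ grow with $L$. A statement holds \emph{for slow $K$} if there is a sequence $\bar K_L\to\infty$ such that it holds whenever $K\to\infty$ and $K\leq\bar K_L$. A quantity that vanishes as $L\to\infty$ and then $K\to\infty$ also vanishes for slow $K$. Countably many such requirements can be met together.

It suffices to prove Theorem \ref{thm lattice} along a subsequence of any given subsequence. We may thus assume that the expected fraction of sites on long cycles converges for each fixed $K$. Two slow choices of $K$ then define the same long cycles, up to a set of sites of expected size $o(N)$.

Let $\nu_B^i$ be the fraction of sites of $B$ that lie on long cycles of color $i$, and let $\nu_B=\sum_i\nu^i_B$. We have $\nu_B^i=|B|^{-1}\sum_\gamma I^i_\gamma$, where the sum is over paths with $2K+1$ steps that start in $B$. Its spin version is $V_B(e_i)$, where $V_B$ is the quadratic form
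\[
V_B(u)=\frac1{|B|}\sum_\gamma g_\gamma(u).
\]

\begin{proposition}\label{prop rank}
Let $|B|\to\infty$. For slow $K$ the forms $V_B$ are tight, and every limit in law can be written $V(u)=v\,(\omega\cdot u)^2$, where $v\in[0,1]$ and $\omega$ is a uniform unit vector independent of $v$.
\end{proposition}

The idea is that long cycles of color $1$ lie in large sign clusters of $\phi^1$, and that these clusters disappear when $M^1=0$. The relation between such clusters and magnetization appears in Chayes \cite{Cha}.

\subsection{Sign clusters}

Following Lupu \cite{Lupu}, replace each edge by an interval of length $1/2\beta$, and interpolate $\phi^1$ by independent Brownian bridges. Let $\zeta$ be the square of the resulting field. An edge is \emph{open} if $\zeta$ has no zero on it. We write $\caC_x$ for the set of sites in the open cluster of $x$, and $\phi^\perp=(\phi^2,\dots,\phi^n)$.

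Given $\phi$, the edge $xy$ is closed if $\phi^1_x\phi^1_y<0$. Otherwise it is open with probability $p_{xy}=1-\e{-4\beta|\phi_x^1\phi_y^1|}$. Given $(|\phi_x^1|)_{x\in\Lambda}$ and $\phi^\perp$, this is the usual coupling of an Ising model with its random-cluster model. So the following facts hold under both $\bbE$ and $\la\cdot\ra$.
\begin{itemize}
\item Given $\zeta$ and $\phi^\perp$, the clusters have independent uniform signs.
\item Given $(|\phi^1_x|)$ and the other edges, $xy$ is open with a probability between $p_{xy}/(2-p_{xy})$ and $p_{xy}$.
\end{itemize}
Define
\[
H=H(\zeta)=\frac1N\sum_x\sqrt{\zeta_x}\,1_{|\caC_x|>K}.
\]

\begin{lemma}\label{lem H}
$\lim_{K\to\infty}\limsup_{L\to\infty}\la(H-|M^1|)^2\ra=0$.
\end{lemma}

\begin{proof}
Consider a local limit of the moduli $|\phi^1_x|$ and of the edges. It is translation invariant. The moduli are almost surely nonzero by Lemma \ref{lem bounds}(a), and the bounds on conditional probabilities pass to the limit. So each edge is open with a conditional probability strictly between $0$ and $1$, given the other edges. A translation invariant percolation on $\bbZ^d$ with this property has at most one infinite cluster \cite{BK,GKN}. By compactness, for fixed $x,y$,
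\be\label{unique}
\lim_{K\to\infty}\limsup_{L\to\infty}\Prob\bigl(|\caC_x|>K,\ |\caC_y|>K,\ \caC_x\neq\caC_y\bigr)=0.
\ee
Jensen's inequality and translation invariance give the first line below, and independence of the signs gives the second:
\begin{align*}
\la H^2\ra&\leq|B_R|^{-2}\sum_{x,y\in B_R}\la|\phi^1_x\phi^1_y|\,1_{|\caC_x|>K,\,|\caC_y|>K}\ra,\\
\la(M^1_{B_R})^2\ra&=|B_R|^{-2}\sum_{x,y\in B_R}\la|\phi^1_x\phi^1_y|\,1_{\caC_x=\caC_y}\ra.
\end{align*}
By \eqref{unique} and Lemma \ref{lem bounds}(a),(b), we get $\limsup_K\limsup_L\la H^2-(M^1)^2\ra\leq0$.

On the other hand $|M^1|\leq H+|D|$, where $D=N^{-1}\sum_x\phi^1_x1_{|\caC_x|\leq K}$. Independence of the signs gives $\la D^2\ra\leq CK/N$. The lemma follows from
\[
(H-|M^1|)^2\leq H^2-(M^1)^2+2|M^1||D|.\qedhere
\]
\end{proof}

\subsection{Coupling cycles and clusters}

Under $\bbE$, the interpolated field is the free field of a Brownian motion on the edges, killed at the sites \cite{Lupu}. We use the isomorphism of Brydges, Fr\"ohlich and Spencer \cite{BFS} and Dynkin \cite{Dyn}. For sites $z_1,\dots,z_{2m}$ and bounded measurable $F$, it states that
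\be\label{Dynkin}
\bbE\Bigl[F(\zeta)\prod_t\phi^1_{z_t}\Bigr]=\sum_{\text{pairings}}\Bigl(\prod_{\{x,y\}}\frac{A(x,y)}2\Bigr)\,\bbE F\Bigl(\zeta+\sum_{\{x,y\}}\tau_{xy}\Bigr).
\ee
The $\tau_{xy}$ are independent of each other and of $\zeta$. Each is the suitably normalized local time of a Brownian path from $x$ to $y$, and its law is symmetric in $x,y$. The sites visited by this path are those of the walk that defines $A$, conditioned to stop at $y$. For fixed $x,y$, their number is tight as $L\to\infty$. Taking $m=1$ and $F=1_{\caC_x\neq\caC_y}$ shows that $x$ and $y$ are almost surely connected in $\zeta+\tau_{xy}$.

Given $(\pi,c)$, sample the following independently: a field $\zeta^0$ with the law of $\zeta$ under $\bbE$; the fields $\tau_{x\pi(x)}$; and $\phi^\perp$, from its Gaussian law weighted by $\prod_{x:c_x\neq1}(\phi_x^{c_x})^2$. Put
\[
\zeta^*=\zeta^0+\sum_{x:\,c_x=1}\tau_{x\pi(x)}.
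\]
Every cycle of color $1$ lies in a single cluster of $\zeta^*$. Let $\gamma$ be a path with $0$ or $2K+1$ steps. When $I^1_\gamma\neq0$, define $\zeta^*_\gamma$ by omitting the jumps along $\gamma$ from the sum. We repeat the proof of Proposition \ref{prop Wick}, with \eqref{Dynkin} in place of Wick's formula. This shows that $(\zeta^*,\phi^\perp)$ has the law of $(\zeta,\phi^\perp)$ under $\la\cdot\ra$, and that
\be\label{coupling}
E\bigl[I_\gamma^1F(\zeta^*_\gamma,\phi^\perp)\bigr]=\bigl\la g_\gamma(e_1)F(\zeta,\phi^\perp)\bigr\ra.
\ee

\begin{proof}[Proof of Proposition \ref{prop rank}]
Let $w:\bbR^2\to[0,1]$ be $1$-Lipschitz. Put $W=w(H(\zeta),|M^\perp|)$, where $M^\perp$ is the average of $\phi^\perp$, and define $W^*$ in the same way from $\zeta^*$.

First fix $K$ and $\gamma$. The terms of $H(\zeta^*)$ and $H(\zeta^*_\gamma)$ differ only at sites within distance $K+1$ of the omitted walks. The number of these sites is tight, and $N^{-1}\sum_x\zeta^*_x$ has bounded mean. By Cauchy-Schwarz, $I^1_\gamma\,(H(\zeta^*)-H(\zeta_\gamma^*))\to0$ in probability.

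Now sum \eqref{coupling} over the paths with $2K+1$ steps that start at $0$. Those of large diameter are controlled by \eqref{Lp}. Since $W$ is translation invariant, we get, uniformly in $w$,
\begin{align}
\la V_B(e_1)W\ra&=E\bigl[1_{c_0=1}1_{0\text{ is on a long cycle}}W^*\bigr]+o(1)\nonumber\\
&\leq E\bigl[1_{c_0=1}1_{|\caC_0(\zeta^*)|>K}W^*\bigr]+o(1)\nonumber\\
&=\Bigl\la\frac1N\sum_x\frac{(\phi^1_x)^2}{|\phi_x|^2}1_{|\caC_x|>K}\,W\Bigr\ra+o(1)\leq\bigl\la\sqrt{H\Xi}\,W\bigr\ra+o(1).\label{key}
\end{align}
Here $\Xi=N^{-1}\sum_x|\phi_x|^{-1}$, which is bounded in $L^3$. The second equality is \eqref{coupling} for paths with no steps. The last step uses $t^2\leq\sqrt t$ on $[0,1]$, and Cauchy-Schwarz.

By Proposition \ref{prop transfer} and the $L^{5/4}$ bound, the distance from $V_B(e_1)$ to $[0,1]$ tends to $0$ in $L^1$. This, \eqref{key} and Lemma \ref{lem H} all hold for slow $K$. The law of $V_B(u)$ is the same for all unit vectors $u$, so $V_B$ is tight. Let $(V,M,\Xi)$ denote a joint limit. Its law is invariant under rotations. In particular $V\geq0$, and ${\rm tr}\,V\leq1$ by Proposition \ref{prop transfer}. From \eqref{key},
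\[
E\bigl[V(e_1)\,w(|M^1|,|M^\perp|)\bigr]\leq E\bigl[\sqrt{|M^1|\Xi}\;w(|M^1|,|M^\perp|)\bigr].
\]
This is an inequality between two finite measures, so it extends to all Borel $w\geq0$.

The choice $w=1_{M=0}$ shows that $V=0$ when $M=0$. By rotation invariance we also have, for every unit vector $u$ and $\delta>0$,
\[
E\bigl[V(u)\,1_{M\neq0,\,|M\cdot u|\leq\delta|M|}\bigr]\leq\sqrt\delta\;E\bigl[\sqrt{|M|\Xi}\;1_{M\neq0,\,|M\cdot u|\leq\delta|M|}\bigr].
\]
Integrate over $u$, divide by the area of the band $\{|u\cdot e_1|\leq\delta\}$, and let $\delta\to0$. We find that, when $M\neq0$, the average of $V$ over the unit vectors orthogonal to $M$ is zero. Since $V\geq0$, it has rank at most one. Rotation invariance gives the stated form.
\end{proof}

\section{Cycle lengths of lattice permutations}\label{sec lattice}

From now on $K$ is slow, and we write $\nu^i=\nu^i_\Lambda$ and $\nu=\nu_\Lambda$.

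\subsection{Contacts between long cycles}

Fix $k\geq2$. We call $\bsx=(x_1,\dots,x_k)\in\Lambda^k$ a \emph{contact} if the sites $\pi^jx_t$, for $-K\leq j\leq K+1$ and $1\leq t\leq k$, are all distinct. Its weight is
\[
J(\bsx)=\prod_{s<t}A(x_s,x_t)\,A(x_s,\pi x_t)\,A(\pi x_s,x_t)\,A(\pi x_s,\pi x_t).
\]
We set $J(\bsx)=0$ if $\bsx$ is not a contact. The weight is symmetric in $x_1,\dots,x_k$, and it has two further properties.
\begin{itemize}
\item[(J1)] For a contact, $J(\bsx)\prod_tA(x_t,\pi x_t)$ is a symmetric function of the $2k$ sites $x_t,\pi x_t$. Indeed, it is the product of $A$ over all pairs of them.
\item[(J2)] The sum of $J(\bsx)$ with one coordinate fixed is at most $1$. Indeed, $J(\bsx)\leq\prod_{t>1}A(x_1,x_t)$, and $A$ is stochastic.
\end{itemize}
Define
\[
\kappa^{ij}=\frac1N\sum_\bsx J(\bsx)\,1_{c_{x_1}=i,\ c_{x_2}=j},\qquad\kappa=\sum_{i,j}\kappa^{ij}.
\]
Then $0\leq\kappa^{ij}\leq\nu^i$ by (J2). Notice that $\nu$ and $\kappa$ do not depend on the colors.

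\begin{proposition}\label{prop factor}
For all $i,j$, we have $\nu^2\kappa^{ij}-\kappa\,\nu^i\nu^j\to0$ in probability, where $\nu^2$ denotes the square of $\nu$.
\end{proposition}

\begin{proof}
A contact corresponds to $k$ disjoint paths $\gamma_t$ with $2K+1$ steps that are followed by $\pi$, the middle step of $\gamma_t$ being $(x_t,\pi x_t)$. The weight $J$ does not change when one of these paths is reversed. Hence
\[
\kappa^{ij}=\frac1N\sum_{\gamma_1,\dots,\gamma_k}J\;I^i_{\gamma_1}I^j_{\gamma_2}\prod_{t=3}^k\sum_{l=1}^nI^l_{\gamma_t}.
\]
This has the form \eqref{XY}. Removing the middle steps leaves $2k$ disjoint paths $\eta_s$ with $K$ steps, each going from a middle site $z_s$ to an outer end $y_s$. The spin version of $\kappa^{ij}$ is therefore $T_L(e_i,e_i,e_j,e_j)$, where
\begin{multline*}
T_L(u_1,u_2,u_3,u_4)=\frac1N\sum_{\eta_1,\dots,\eta_{2k}}\ \prod_{r<s}A(z_r,z_s)\prod_{s=1}^{2k}\frac{A(\eta_s)}{\prod_{x\in\eta_s}|\phi_x|^2}\\
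\times\prod_{s=1}^4(u_s\cdot\phi_{y_s})\prod_{t=3}^k(\phi_{y_{2t-1}}\cdot\phi_{y_{2t}}).
\end{multline*}
This is a \emph{symmetric} four-linear form. It is determined by finitely many values $T_L(u,u,u,u)$ with $|u|=1$. These all have the same law, so $T_L$ is tight by Proposition \ref{prop transfer}.

Let $(V,T)$ be a limit of $(V_\Lambda,T_L)$. By Proposition \ref{prop transfer}, the array $(\nu^i,\kappa^{ij})$ converges in law to $(V(e_i),T(e_i,e_i,e_j,e_j))$. Rotation invariance and continuity imply that, almost surely, for all orthonormal $u,u'$,
\[
0\leq T(u,u,u,u)\leq V(u),\qquad0\leq T(u,u,u',u')\leq V(u).
\]
By Proposition \ref{prop rank}, $V(u)=v(\omega\cdot u)^2$. If $u\perp\omega$, then $T(u,u,u,u)=T(u,u,\omega,\omega)=0$. Positivity of the quartic form at $t\omega+u$ gives
\[
t^4\,T(\omega,\omega,\omega,\omega)+4t^3\,T(\omega,\omega,\omega,u)+4t\,T(\omega,u,u,u)\geq0\qquad\text{for all }t\in\bbR.
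\]
So the coefficients of $t$ and $t^3$ vanish. Thus $T=a\,\omega^{\otimes4}$ for some $a\geq0$. The limit of $(\nu^i,\kappa^{ij})$ is then $(v\omega_i^2,a\omega_i^2\omega_j^2)$, which satisfies the claimed identity.
\end{proof}

\begin{proposition}\label{prop positive}
In every limit in law of $(\nu,\kappa)$, we have $\kappa>0$ almost surely on $\{\nu>0\}$.
\end{proposition}

\begin{proof}
We first claim that
\be\label{all colors}
\lim_{R\to\infty}\limsup_{L\to\infty}E\bigl[\nu_{B_R}1_{\nu^1_{B_R}=0}\bigr]=0.
\ee
Otherwise the expectation stays away from $0$ along a subsequence with $R=R_L\to\infty$ and $R_L\leq L$. Replacing $K$ by a slower sequence changes $(\nu^i_{B_R})$ by $o(1)$ in $L^1$. By Propositions \ref{prop transfer} and \ref{prop rank}, every limit of this vector is therefore of the form $(v\omega_i^2)$, where $\omega_1\neq0$ almost surely. The integrand in \eqref{all colors} is an upper semicontinuous function of the vector, so we have a contradiction.

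If $B_R$ meets fewer than $k$ long cycles, then with conditional probability at least $2^{-k}$ none of them has color $1$. Call a translate of $B_R$ \emph{good} if it meets at least $k$ long cycles and none of its sites jumps farther than $R'$. Let $\epsilon>0$. By \eqref{all colors} and \eqref{Lp}, we can choose $R$ and then $R'$ so that $E[\nu_{B_R}1_{B_R\text{ not good}}]\leq\epsilon$ for large $L$.

Sites on distinct long cycles always form a contact. So a good cube contains a contact of weight at least $c(k,R,R')>0$, and the fraction of good translates is at most $C\kappa$. Since $\nu=N^{-1}\sum_x\nu_{B_R+x}$, we get $E(\nu-C\kappa)_+\leq\epsilon$. In the limit, $E[\nu1_{\kappa=0}]\leq\epsilon$.
\end{proof}

\subsection{The Poisson-Dirichlet law}

\begin{proof}[Proof of Theorem \ref{thm lattice}]
Let $f:[0,1]\to[0,1]$ be continuous and zero near $0$, and let $\delta>0$. Define a measure on triples $(\pi,c,\bsx)$ by
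\[
\hat E(F)=E\Bigl[\frac{f(\nu)}{N\max(\kappa,\delta)}\sum_\bsx J(\bsx)F(\pi,c,\bsx)\Bigr].
\]
Its marginal on $(\pi,c)$ has density $f(\nu)\min(1,\kappa/\delta)\leq1$. Let $\sigma\in\caS_k$ be the first return map of $\pi$ on $\{x_1,\dots,x_k\}$.

\emph{Step 1: $\sigma$ is asymptotically Ewens.} Given a contact $\bsx$ and $\tau\in\caS_k$, define $\pi'$ by $\pi'(x_t)=\pi(x_{\tau(t)})$, and $\pi'=\pi$ elsewhere. Then $\bsx$ is a contact of $\pi'$, with first return map $\sigma\tau$. The quantities $\nu$ and $\#\pi-\#\sigma$ are unchanged. So is $J(\bsx)\prod_xA(x,\pi x)$, by (J1).

The weight of another $k$-tuple can change only if it contains one of the $k(2K+2)$ sites $\pi^jx_t$. By (J2), $\kappa$ changes by at most $k^2(2K+2)/N$. So the $k!$ rewirings have weights proportional to $\theta^{\#(\sigma\tau)}(1+o(1))$, uniformly. For any function $\Psi$ on $\caS_k$, we obtain
\be\label{Ewens}
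\hat E(\Psi(\sigma))=\hat E(1)\,E_{\rm Ewens}(\Psi)+o(1).
\ee

\emph{Step 2: $\sigma$ approximates the cycle lengths.} Let $a=\nu^1/\nu$ and $D=\frac1k\sum_t1_{c_{x_t}=1}-a$. Expanding the square and using the symmetry of $J$, we get
\[
\frac1N\sum_\bsx J(\bsx)D^2\leq\frac\kappa k+\Bigl|\kappa^{11}-2a\sum_j\kappa^{1j}+a^2\kappa\Bigr|.
\]
On the support of $f$, the last term is bounded and tends to $0$ in probability, by Proposition \ref{prop factor}. Thus $\hat E(D^2)\leq1/k+o(1)$.

Let $k_C$ be the number of the $x_t$ that lie on the cycle $C$. Then
\[
D=\sum_{C\text{ long}}\Bigl(\frac{k_C}k-\frac{|C|}{\nu N}\Bigr)1_{C\text{ has color }1}.
\]
Under $\hat E$, the colors of the cycles are independent and uniform given $(\pi,\bsx)$. Each indicator has variance at least $1/2n$. Bounding $\hat E(D^2)$ from below by the conditional variance, we get
\be\label{l2}
\hat E\sum_{C\text{ long}}\Bigl(\frac{k_C}k-\frac{|C|}{\nu N}\Bigr)^2\leq\frac{2n}k+o(1).
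\ee

\emph{Step 3: proof of} (a). The nonzero $k_C$ are the cycle lengths of $\sigma$, and decreasing rearrangement does not increase $\ell^2$ distances. Let $\Phi$ be a bounded $1$-Lipschitz function of finitely many coordinates. Let $\Phi_k$ be its mean at the normalized cycle lengths of an Ewens permutation in $\caS_k$. By \eqref{Ewens} and \eqref{l2},
\[
\limsup_{L\to\infty}\Bigl|E\Bigl[f(\nu)\min(1,\kappa/\delta)\Bigl(\Phi\bigl((\ell^{(i)}/\nu N)_i\bigr)-\Phi_k\Bigr)\Bigr]\Bigr|\leq\sqrt{2n/k}.
\]
By Proposition \ref{prop positive}, letting $\delta\to0$ removes the factor $\min(1,\kappa/\delta)$. As $k\to\infty$, $\Phi_k$ tends to the mean of $\Phi$ under $\PD(\theta)$. We also have $\ell^{(1)}/N\leq\nu+o(1)$, which deals with the event where the limit of $\nu$ is zero. This proves (a) with $\nu$ in place of $\nu_L$.

We may assume that $2K+1\leq\lambda_L$. Then, for each $m$,
\[
\frac{\ell^{(1)}+\dots+\ell^{(m)}-m\lambda_L}N\leq\nu_L\leq\nu.
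\]
Since $\sum_iP_i=1$, it follows that $\nu-\nu_L\to0$ in probability.

\emph{Step 4: proof of} (b). The short cycles have independent colors, so the fraction of sites of color $1$ is $\nu^1+(1-\nu)/n+o(1)$ in probability. Its spin version is $Q(e_1)$. Consider a joint limit $(Q,V,M)$. By Proposition \ref{prop transfer}, Lemma \ref{lem bounds}(c) and rotation invariance, we have almost surely, for all unit vectors $u$,
\[
\frac{1-{\rm tr}\,V}n\leq Q(u)\leq(M\cdot u)^2+\frac G{2\beta}.
\]
Choosing $u\perp M$ gives ${\rm tr}\,V\geq1-\theta G/\beta$. Since ${\rm tr}\,V$ has the limit law of $\nu$, this proves (b).
\end{proof}

\subsection{The critical point when $\theta=1$}

The next proof combines correlation inequalities with convexity of the pressure, in the manner of \cite{MMP}.

\begin{proof}[Proof of Theorem \ref{thm one}]
Write $\sqrt{1+2d\beta}\,\phi_x=r_x(\cos\vartheta_x,\sin\vartheta_x)$. These variables have density proportional to
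\[
\prod_xr_x^3\e{-r_x^2}\prod_{\text{edges }xy}\e{b_{xy}r_xr_y\cos(\vartheta_x-\vartheta_y)},\qquad b_{xy}=b:=\frac{2\beta}{1+2d\beta}.
\]
We also allow smaller nonnegative couplings $b_{xy}$. Given $r$, Ginibre's inequalities \cite{Gin} state that the functions $\cos\sum_xm_x\vartheta_x$, with integer $m_x$, have nonnegative means and covariances. Let $F(r)$ be the integral of the above weight over the angles. It follows that $\partial_{r_x}\partial_{r_y}\log F\geq0$ for $x\neq y$, and $\partial_{r_x}\partial_{b_{yz}}\log F\geq0$. By the FKG inequality \cite{FKG}, the law of $r$ is stochastically increasing in the couplings. Hence $\la\cos2(\vartheta_x-\vartheta_y)\ra$ is nondecreasing in $\beta$.

For $x\neq y$, Proposition \ref{prop Wick} gives
\[
\Prob(x,y\text{ on the same cycle})=E\bigl((-1)^{c_x+c_y}\bigr)=\tfrac12\la\cos2(\vartheta_x-\vartheta_y)\ra.
\]
Define $\nu(\beta)=\limsup_L(E\nu_L^2)^{1/2}$. Under $\PD(1)$ we have $E\sum_iP_i^2=\frac12$, so Theorem \ref{thm lattice} gives
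\[
\nu(\beta)^2=\limsup_{L\to\infty}\frac1{N^2}\sum_{x,y}\la\cos2(\vartheta_x-\vartheta_y)\ra.
\]
Thus $\nu(\beta)$ is nondecreasing, and it is positive for $\beta>G$.

As in \cite{GRU,KTW}, replacing a cycle by fixed points shows that the cycle of $0$ has length $j\geq2$ with probability at most $(A(0,0)^{-1}-1)^j\leq(2d\beta)^j$. So $\beta_{\rm c}=\inf\{\beta:\nu(\beta)>0\}$ lies in $[\frac1{2d},G]$, and (a) holds.

For (b), place $\lfloor L/R\rfloor^d$ disjoint cubes of side $R$ in $\Lambda$. Set $b_{xy}=0$ on the edges that are not inside a cube, and let $r'$ be the moduli in this system. We can couple $r$ and $r'$ so that $r'\leq r$. The logarithm of the partition function is convex and nondecreasing in the couplings. By Lemma \ref{lem bounds}(a), the removal of edges changes it by at most $CN(1/R+R/L)$. So the pressures of the torus and of a single cube converge to the same convex function of $b$.

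Outside a countable set of $b$, this function is differentiable, and the derivatives of both pressures converge to its derivative. By scaling, in either system the mean of $r_x^2$ per site equals $2$ plus $b$ times the derivative of the pressure. Therefore
\be\label{radial}
\lim_{R\to\infty}\limsup_{L\to\infty}\frac1N\sum_xE\,|r_x^2-r_x'^2|=0.
\ee

For a fixed loop $\gamma$, consider $Y=N^{-1}\sum_x\prod_{y\in\gamma+x}r_y^{-2}$. By Lemma \ref{lem bounds}(a), replacing $r_y^2$ by $\max(r_y^2,\epsilon)$ causes a small error in $L^1$. By \eqref{radial}, so does then replacing $r$ by $r'$, for large $R$. The resulting average converges to a constant as $L\to\infty$, since the cubes are independent. Hence $Y$ converges in $L^1$ to a constant.

By Proposition \ref{prop transfer} and \eqref{Lp}, the fraction of sites on cycles of length at most $j$ converges in probability to a constant, for every $j$. The same then holds for $\nu$ when $K$ is slow, and so for $\nu_L$. The constant must be $\nu(\beta)$, and (b) follows from Theorem \ref{thm lattice}(a).
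\end{proof}

\section{Cycle lengths in the annealed model}\label{sec annealed}

We now consider the model \eqref{annealed}, with $\nu$ as in \eqref{crit dens}. Put $\theta_j=\e{-\alpha_j}$, $w_j=|\Lambda|\,p_L^{*j}(0)$ (convolution on the torus), and $a_j=\theta_jw_j$. After integration of the positions, a cycle of length $j$ has weight $a_j$ \cite[Proposition 3.1]{BU}. So
\[
\Prob((r_j))=\frac1{Z_N}\prod_j\frac{(a_j/j)^{r_j}}{r_j!}.
\]
We use two standard consequences \cite{ABT}. First, for any $z>0$, $(r_j)$ has the law of independent Poisson variables $(R_j)_{j\leq N}$ with means $a_jz^j/j$, conditioned on $S:=\sum_jjR_j=N$. We write $P_z$ for the unconditioned law. Second, summing over ordered tuples of distinct cycles,
\be\label{moments}
E\sum_{C_1,\dots,C_m}\prod_{t=1}^m|C_t|\,1_{|C_t|=j_t}=\frac{Z_{N-j_1-\dots-j_m}}{Z_N}\prod_{t=1}^ma_{j_t},
\ee
where all partition functions refer to the same box. In particular $\sum_ja_jZ_{N-j}=NZ_N$.

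\begin{lemma}\label{lem w}
We have $w_j\leq C|\Lambda|$, and $w_j/|\Lambda|\to p^{*j}(0)$ for each $j$. Moreover,
\[
\lim_{K\to\infty}\limsup_{L\to\infty}\frac1N\sum_{j>K}|w_j-1|=0.
\]
Finally, $w_j\leq CN/j$ for $j\leq N$, and $w_j\to1$ uniformly in $j\geq\epsilon N$, for each $\epsilon>0$.
\end{lemma}

\begin{proof}
The functions $p_L$ are uniformly bounded and converge to $p$ locally in $L^1$. For $j\geq2$, $p_L^{*j}(0)=\int_{\bbR^d}p^{*(j-1)}(-y)p_L(y)\dd y$. With \eqref{A1}, this gives the first two claims.

Parseval's identity gives $\sum_k|\hat p(k)|^2\leq C|\Lambda|$, where $k\in\bbZ^d/L$. For $j\geq2$ we thus have $w_j=\sum_k\hat p(k)^j$, and $|w_j-1|\leq\bar w_j:=\sum_{k\neq0}|\hat p(k)|^j$. Let $\gamma=\sup_{|k|\geq\delta}|\hat p(k)|<1$. Then
\[
\sum_{j>K}\bar w_j\leq\sum_{0<|k|<\delta}\frac1{1-|\hat p(k)|}+C|\Lambda|\frac{\gamma^{K-1}}{1-\gamma},
\]
and \eqref{A2} gives the third claim. The last two follow from $j\bar w_j\leq2\sum_{i>j/2}\bar w_i$, which holds because $\bar w_j$ is nonincreasing.
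\end{proof}

\begin{proof}[Proof of Theorem \ref{thm annealed}(a)]
Let $g(z)=\sum_j\theta_jp^{*j}(0)z^j$, which is finite for $z<1$. Let $z_*=\sup\{z\in(0,1):g(z)<\rho\}$, so that $g(z_*)=\min(\rho,\rho_{\rm c})$.

Take $z<z_*$. One way to have $S=N$ is that each $R_j$ with $j\leq K$ equals the integer part of its mean, and that all remaining points form a single cycle. We estimate this probability with Lemma \ref{lem w} and $\alpha_j=o(j)$, and let $K\to\infty$. This gives
\[
\liminf_{L\to\infty}|\Lambda|^{-1}\log P_z(S=N)\geq(\rho-g(z))\log z.
\]
The right side tends to $0$ as $z\uparrow z_*$. For fixed $j$ and $\epsilon$, the event $|jR_j/|\Lambda|-\theta_jp^{*j}(0)z_*^j|>\epsilon$ has probability at most $\e{-c|\Lambda|}$ under $P_z$, with $c>0$ independent of $z$ near $z_*$. Hence $jr_j/|\Lambda|\to\theta_jp^{*j}(0)z_*^j$ in probability. The claim follows by summing over $j\leq K$.
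\end{proof}

\begin{proposition}\label{prop macro}
In cases (b) and (c), every limit in law $(X_i)$ of $(\ell^{(i)}/N)$ satisfies $\sum_iX_i=\nu$ almost surely.
\end{proposition}

\begin{proof}
Fix $\delta>0$, and let $\epsilon<\delta$. Let $F$ be the event that the cycles with lengths in $(K,\epsilon N]$ contain at least $2\delta N$ points. By the previous proof, it suffices to show that $\limsup_L\Prob(F)\to0$ as $K\to\infty$ and $\epsilon\to0$.

On $F$, draw these cycles without replacement, with probabilities proportional to their lengths, until their total length reaches $\delta N$. At least two draws are needed. A given outcome $C_1,\dots,C_m$ has probability at most $\prod_t(|C_t|/\delta N)$.

In both cases there is $B\geq1$ such that $\theta_i\theta_j\leq B\theta_{i+j}$ for all large $i,j$. Put $h_j=Bw_j1_{K<j\leq\epsilon N}/\delta N$. By \eqref{moments},
\[
\Prob(F)\leq\sum_{s\geq\delta N}\theta_s\frac{Z_{N-s}}{Z_N}\sum_{m\geq2}h^{*m}(s).
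\]
One of $m$ numbers with sum $s$ is at least $s/m$, and $h_j\leq C/\delta j$. So $h^{*m}(s)\leq Cm^2\|h\|_1^{m-1}/\delta s$. By Lemma \ref{lem w}, $\sum_{s\geq\delta N}\theta_sZ_{N-s}\leq2NZ_N$ for large $L$. Thus
\[
\Prob(F)\leq C\delta^{-2}\sum_{m\geq2}m^2\|h\|_1^{m-1}.
\]
Lemma \ref{lem w} shows that $\limsup_L\|h\|_1\to0$ as $K\to\infty$ and $\epsilon\to0$.
\end{proof}

For such a limit, define measures $\mu_m$ on $(0,\infty)^m$ by
\[
\mu_m(f)=E\sum_{i_1,\dots,i_m\text{ distinct}}X_{i_1}\cdots X_{i_m}f(X_{i_1},\dots,X_{i_m}).
\]
For continuous $f$ with compact support, \eqref{moments} gives
\be\label{mu}
\mu_m(f)=\lim\frac1{N^m}\sum_{j_1,\dots,j_m}f\Bigl(\frac{j_1}N,\dots,\frac{j_m}N\Bigr)\frac{Z_{N-j_1-\dots-j_m}}{Z_N}\prod_ta_{j_t}.
\ee
The first $m$ terms of the size-biased ordering of $(X_i)$ have law $\mu_m(\dd x)/\prod_{t=1}^m(\nu-x_1-\dots-x_{t-1})$. Comparing with the beta construction, we see that $(X_i/\nu)$ has law $\PD(\theta)$ if and only if each $\mu_m$ has density
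\be\label{PD density}
\theta^m\bigl(1-(x_1+\dots+x_m)/\nu\bigr)^{\theta-1}1_{x_1+\dots+x_m<\nu}.
\ee

\begin{proof}[Proof of Theorem \ref{thm annealed}(b) and (c)]
In case (c), $a_ia_j/a_{i+j}\to0$ uniformly in $i,j\geq\epsilon N$. Since $\sum_sa_sZ_{N-s}=NZ_N$, \eqref{mu} gives $\mu_2=0$. So $X_2=0$, and $X_1=\nu$ by Proposition \ref{prop macro}.

In case (b), let $q(s)=P_1(S=s)$, so that $Z_{N-s}/Z_N=q(N-s)/q(N)$. We need two estimates on $q$.

First, fix a small $\epsilon$. By Lemma \ref{lem w}, $\sum_{j\leq\epsilon N}a_j\leq(1-\frac34\nu)N$ for large $L$. The probability that $R_j=0$ for all $j>\epsilon N$ is bounded below. With Markov's inequality, we get $P_1(S\leq(1-\frac\nu2)N)\geq c$. Hence
\be\label{q lower}
Nq(N)=\sum_ja_jq(N-j)\geq c'>0.
\ee

Second, let $\theta_*=\frac12\inf_j\theta_j$ and let $\epsilon>0$ be arbitrary. For large $L$, $S$ has an independent summand that is compound Poisson, with intensity $\theta_*/j$ on $(\epsilon N,N]$. Except with probability $\epsilon^{\theta_*}+o(1)$, this summand contains a term with law proportional to $1/j$ on that interval. A shift by $t$ changes this law by at most $C_\epsilon|t|/N$ in total variation. Thus
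\be\label{q shift}
\sum_s|q(s+t)-q(s)|\leq3\epsilon^{\theta_*}+C_\epsilon|t|/N.
\ee

By \eqref{q lower}, \eqref{q shift} and the Kolmogorov-Riesz criterion, every sequence of $L$ has a subsequence along which $q(N-\lceil xN\rceil)/q(N)$ converges in $L^1(0,\infty)$ to some $U(x)$. We may also assume that $\theta_{\lceil xN\rceil}$ converges weak-$*$ in $L^\infty(0,\infty)$ to some $b(x)$. Then \eqref{mu} shows that $\mu_m$ has density
\be\label{density}
b(x_1)\cdots b(x_m)\,U(x_1+\dots+x_m);
\ee
rounding errors are negligible by \eqref{q shift}. The averages of $(\theta_j)$ converge to $\theta$ if and only if every weak-$*$ limit $b$ equals $\theta$ almost everywhere.

Suppose that $b=\theta$. By Proposition \ref{prop macro}, $\mu_1$ has mass $\nu$ and is supported on $(0,\nu]$, and the first marginal of $\mu_2$ is $(\nu-x)\mu_1(\dd x)$. So $(\nu-x)U(x)=\theta\int_x^\nu U$ and $\theta\int_0^\nu U=\nu$. This gives $U(x)=(1-x/\nu)^{\theta-1}$ on $(0,\nu)$, and \eqref{density} agrees with \eqref{PD density}.

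Conversely, suppose that the cycle lengths converge to $\PD(\theta)$, and let $b$ be any weak-$*$ limit. Comparing \eqref{PD density} and \eqref{density} for $m=1,2$, we get $b(x)b(y)=\theta\,b(x+y)$ for almost all $x,y$ with $x+y<\nu$. Replacing $N$ by $sN$ shows that $b(s\,\cdot)$ is also a weak-$*$ limit, for every integer $s\geq1$. So the identity holds for almost all $x,y>0$. The bounded function $\log(b/\theta)$ is thus additive almost everywhere. Its essential supremum $u$ satisfies $2u\leq u$, and likewise for its negative. Hence $b=\theta$.
\end{proof}

\end{document}
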